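\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OS}{O_{K,S}}
\newcommand{\M}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\YY}{\mathcal Y}
\newcommand{\VV}{\mathbb V}
\newcommand{\UU}{\mathbb U}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\begin{document}

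\title{On Calabi--Yau threefolds with good reduction and few moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
We prove the Shafarevich finiteness conjecture, over any number field, for Calabi--Yau threefolds of given degree in projective space with $h^{2,1}\le 2$. For $h^{2,1}=3$ we show that the threefolds with good reduction are not Zariski dense in moduli, and that finiteness holds for those whose Hodge structure has only scalar endomorphisms.

\section{Introduction}

In papers of Lawrence, Venkatesh \cite{LV} and of Lawrence, Sawin \cite{LS}, $p$-adic period maps are used to bound the set of varieties of a given type over a number field $K$ which have good reduction outside a finite set $S$ of places. The {\it Shafarevich conjecture} for this type of variety is the assertion that the set is finite. Our purpose is to prove it for Calabi--Yau threefolds with at most two moduli, and to prove a large part of it for three moduli.

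What stands in the way? To see this, it is useful to look at three situations in which results are available.

(1) {\bf Curves and abelian varieties.} Here the conjecture is the theorem of Faltings \cite{Fa1}. He proves along the way that the Galois representations involved are semisimple.

(2) {\bf Varieties controlled by an abelian variety.} For K3 surfaces \cite{A2}, and for complete intersections of Hodge level one \cite{JL}, the problem is reduced to (1) by means of the Kuga--Satake variety, resp.\ the intermediate Jacobian.

(3) {\bf Families with large Hodge numbers.} In \cite{LV} it is shown that hypersurfaces of large dimension and degree over $\Q$ with good reduction outside $S$ are not Zariski dense, comp.\ also \cite{BKU}. For many subvarieties of abelian varieties the same method gives finiteness \cite{LS, KrM}. Semisimplicity is not known in these cases, and its possible failure is absorbed by inequalities between Hodge numbers.

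Now let $X$ be a Calabi--Yau threefold with $h=h^{2,1}(X)$ moduli. For $h=1$ the moduli space is a curve, and the theorems of Siegel and Faltings apply. For $h\ge2$, a family with full symplectic monodromy is not of type (2), and for $h=2,3$ it does not satisfy the inequalities of \cite{LV}, Thm.~10.1. We know of no earlier result in these cases. Examples with $h=2$, resp.\ $h=3$, are the mirrors of the anticanonical hypersurfaces in $\PP^2\times\PP^2$, resp.\ $\PP^1\times\PP^1\times\PP^2$.

We keep the framework of \cite{LV}, including its use of purity to control subrepresentations. The gain comes from a choice of $p$ for which the crystalline Frobenius generates a {\it maximal torus} of the Zariski closure of the Galois image. This rests on Serre's theory of Frobenius tori \cite{Se2}, which was combined with $p$-adic Hodge theory, for a different purpose, by Pink \cite{P}. The Hodge cocharacters at all places above $p$ can then be moved into one torus, and what remains is a count of roots of $\Sp_6$ and $\Sp_8$. For smaller monodromy groups we construct a family of abelian varieties instead. Two kinds of surfaces in the case $h=3$ escape both arguments, and we prove nothing for $h\ge4$.

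The results are stated in section \ref{results}. Section \ref{monodromy} lists the possible monodromy groups, and section \ref{classical} disposes of the cases which reduce to curves or abelian varieties. Sections \ref{flags} and \ref{symplectic} treat symplectic monodromy. In section \ref{descent} we finish the proof and pass from $\Qb$ to $K$. The last section comments on what is left open.

\section{Integral sets of Calabi--Yau threefolds}\label{results}

All number fields are taken inside $\Qb\subset\C$. A {\it Calabi--Yau threefold} is a smooth projective geometrically connected threefold $X$ in characteristic zero with trivial canonical bundle and $H^1(X,\mathcal O_X)=0$. The Hodge numbers of $H^3(X)$ are $(1,h,h,1)$. For $X$ over $\C$ we write $\End\, H^3(X)$ for the endomorphism algebra of the rational Hodge structure.

By a {\it family} we mean a smooth projective morphism $f:X\to Y$ of varieties over $\Qb$, with a relatively ample line bundle, whose fibers are Calabi--Yau threefolds. If $Y$ is irreducible, it maps to a quasi-projective coarse moduli space $\M$ of polarized threefolds \cite{V}, which has pure dimension $h$ near the image. We denote by $r$ the dimension of the image. We have
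\[
H^1(X_y,T_{X_y})\simeq {\rm Hom}(H^{3,0},H^{2,1}).
\]
Hence, for smooth $Y$, the Kodaira--Spencer map, the differential of the period map, and the derivative of the line $H^{3,0}$ all have the same kernel. Their generic rank is $r$.

A subset $\Sigma\subset Y(\Qb)$ is called {\it integral} if $\Sigma\subset\YY(\OS)$ for some $K$, some $S$, and some model $\YY$ of $Y$ of finite type over $\OS$. Any two models become isomorphic when $K$ and $S$ are enlarged.

{\bf Fact:} {\it Integral sets are preserved by images under morphisms, by intersection with closed subvarieties, and by preimages under finite \'etale maps. If $Y'\to Y$ is projective and an isomorphism over an open set $Y^\circ$, and $\Sigma$ is integral in $Y$, then $\Sigma\cap Y^\circ$ is integral in $Y'$.}

The third assertion is the theorem of Chevalley--Weil together with Hermite's theorem, cf.\ \cite{Se3}, \S4.2. The last one is the valuative criterion of properness.

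\begin{theo}\label{main}
Let $f:X\to Y$ be a family with $h\le3$. Assume that $Y$ is irreducible and contains a Zariski dense integral set. Then one of the following holds.

(i) All fibers of $f$ are isomorphic as polarized varieties.

(ii) We have $h=3$ and $r=2$, and $\End\,H^3(X_y)\ne\Q$ for all $y\in Y(\C)$.
\end{theo}

Fix $K$, $S$ and positive integers $N$, $\delta$. Let $\mathcal C_h$ be the set of Calabi--Yau threefolds $X\subset\PP^N_K$ of degree $\delta$ with $h^{2,1}(X)=h$ whose closure in $\PP^N_{\OS}$ is smooth over $\OS$. We take them up to isomorphism of polarized $K$-varieties.

\begin{cor}\label{shaf}
(i) For $h\le2$, the set $\mathcal C_h$ is finite.

(ii) The moduli points of $\mathcal C_3$ lie in a closed subset of dimension at most $2$. Only finitely many $X\in\mathcal C_3$ have $\End\,H^3(X_\C)=\Q$.
\end{cor}

Let $\VV=R^3f_*\Q$ on $Y(\C)$, let $\Gamma$ be its monodromy group, and let $G$ be the Zariski closure of $\Gamma$. By the Fact, in proving Theorem \ref{main} we may replace $Y$ by a resolution of singularities, and then by a connected finite \'etale cover. {\it Until the end of section \ref{symplectic} we therefore assume that $Y$ is smooth and connected, $\Gamma$ is torsion free, and $G$ is connected.}

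\section{Monodromy}\label{monodromy}

We will use the following results of Deligne and Andr\'e, see \cite{De}, Prop.~1.13, and \cite{A1}.

{\bf Fact:} {\it The group $G$ is semisimple, and is normalized by the Hodge cocharacter. The lifted period map takes values in one $G(\R)$-orbit. The variation $\VV_\C$ is a direct sum of complex variations of Hodge structure whose local systems are irreducible. On an irreducible local system such a structure is unique up to a shift of the bigrading.}

\begin{prop}\label{list}
Let $h\le3$ and $r\ge2$. Then one of the following holds.

(a) $G$ is the full symplectic group $\Sp_{2h+2}$.

(b) A finite \'etale cover of $Y_\C$ carries a polarized integral variation of type $(1,0)+(0,1)$ with non-constant period map.

(c) We are in case (ii) of Theorem \ref{main}.
\end{prop}

\begin{proof}
Let $\UU$ be the irreducible summand of $\VV_\C$ containing $H^{3,0}$, and let $(1,a,b,c)$ be its Hodge numbers. Then $a\ge r\ge2$. If $c=1$, then $\UU=\overline\UU$ and $a=b$. If $c=0$, then $\UU\cap\overline\UU=0$ and $a+b\le h$. Note also that $G$ is not of type $A_1$, since the orbit of the Hodge flag has dimension at least $2$. There are four cases.

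{\it Case $c=1$, $\UU\neq\VV_\C$.} Then $h=3$ and $a=r=2$. The summand $\UU$ is the only one of rank $6$, hence is defined over $\Q$. This gives (c).

{\it Case $b=c=0$.} The Hodge numbers $(1,a)$ of $\UU$ and $(a,1)$ of $\overline\UU$ do not agree up to shift, so these local systems are not isomorphic. The other summands have rank at most $2$. Hence $\UU\oplus\overline\UU$ is defined over $\Q$. We give it a new Hodge structure by
\[
H^{1,0}=\UU^{3,0}\oplus(\overline\UU)^{1,2},\qquad H^{0,1}=\UU^{2,1}\oplus(\overline\UU)^{0,3}.
\]
Both summands of $H^{1,0}$ are steps of Hodge filtrations, and so vary holomorphically. Since $i^{3}=i^{-1}$, the negative of the original polarization polarizes the new structure. This gives (b). The construction is van Geemen's half twist \cite{G}; it produces abelian varieties of Picard type, as in \cite{KR}, \S6.

{\it Case $\UU=\VV_\C$.} The connected irreducible subgroups of $\Sp_6$ and $\Sp_8$ are the whole group, $\SL_2$, and the images of $\SL_2^2$ on $\std\otimes\Sym^2$ and of $\SL_2^3$ on $\std\otimes\std\otimes\std$. So either (a) holds, or we have one of these two tensor products.

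{\it Case $(1,a,b,c)=(1,2,1,0)$.} Then $h=3$, $r=2$ and $\VV_\C=\UU\oplus\overline\UU$. The group $G_\C$ acts faithfully on $\UU$, as $\SL_4$, $\Sp_4$ or ${\rm SO}_4$. For $\SL_4$, the local systems $\UU$ and $\overline\UU\simeq\UU^\vee$ are not isomorphic. The endomorphisms of $\VV$ then form a quadratic algebra which preserves the Hodge decomposition, and (c) holds.

For $\Sp_4$, the flat alternating form on $\UU$ pairs $\UU^{3,0}$ with $\UU^{1,2}$ and is non-degenerate on $\UU^{2,1}$. Let $\omega$ be a local generator of $\UU^{3,0}$. Differentiating $\langle\omega,\partial_i\omega\rangle=0$ shows that $\langle\partial_j\omega,\partial_i\omega\rangle$ is symmetric in $i$ and $j$, hence zero. Thus the $\partial_i\omega$ span an isotropic subspace of $\UU^{2,1}$, contrary to $r=2$. There remains ${\rm SO}_4$, the image of $\SL_2^2$ on $\std\otimes\std$.

It remains to treat the three tensor products $\UU=\bigotimes_{i=1}^k\Sym^{n_i}$. Let $m_i\geq 0$ be the largest weight of the Hodge cocharacter on the $i$-th factor $\mathfrak{sl}_2$. The top Hodge number of $\UU$ is $1$, so all $m_i\ge1$. In each case the length $\sum m_in_i$ of the Hodge decomposition of $\UU$ is equal to $\sum n_i$. Hence all $m_i=1$. It follows that $G_\R$ is isogenous to $\SL_{2,\R}^k$, and that the lifted period map takes values in a product $\mathfrak H^k$ of upper half planes.

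The simply connected cover of $G$ is therefore a product of groups ${\rm Res}\,\SL_1(B_j)$, for totally indefinite quaternion algebras $B_j$ over totally real fields. Its action on $\bigoplus B_j$ gives an equivariant holomorphic embedding of $\mathfrak H^k$ in a Siegel space \cite{Sh}. A subgroup of finite index in $\Gamma$ lifts to a subgroup of an arithmetic group in the cover. This gives (b).
\end{proof}

\section{Curves and abelian varieties}\label{classical}

\begin{lem}\label{abelian}
In case (b) of Proposition \ref{list}, no integral set is Zariski dense in $Y$.
\end{lem}

\begin{proof}
After a finite \'etale cover, which is defined over $\Qb$, we obtain a non-constant holomorphic map from $Y(\C)$ to a fine moduli space $\mathcal A$ of polarized abelian varieties with level structure. It is algebraic by \cite{Bo}. Hence it maps any integral set into $\mathcal A(A)$, for some finitely generated normal subring $A\subset\C$. The set $\mathcal A(A)$ is finite, by the Shafarevich conjecture for abelian schemes over such rings \cite{Fa2}. So the integral set lies in finitely many fibers.
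\end{proof}

\begin{lem}\label{curves}
If $r=1$, then no integral set is Zariski dense in $Y$.
\end{lem}

\begin{proof}
The map $Y\to\M$ factors through a surjection $Y\to C$ onto a smooth curve over $\Qb$, with connected general fiber. Over a dense open subset $C^\circ$ this is a topological fibration. Along its fibers the Hodge structure is constant, so the monodromy there is finite, hence trivial. Thus $\Gamma$ is a quotient of $\pi_1(C^\circ)$.

A small loop around a point of $C\setminus C^\circ$ has a power which lifts to a contractible loop in $Y$. Its image in $\Gamma$ is therefore trivial, and $\Gamma$ is a quotient of $\pi_1(C)$. Since $G$ is semisimple and non-trivial, $\pi_1(C)$ is not abelian. By the theorems of Siegel and Faltings, every integral set in $C$ is finite.
\end{proof}

\section{Flags}\label{flags}

In this section we work over an algebraically closed field of characteristic zero. Let $V$ be a symplectic space of dimension $2h+2$, with $h=2$ or $3$. Let $\FF$ be the variety of flags $F^3\subset F^2$ consisting of a line and a Lagrangian. Its dimension is $8$, resp.\ $13$.

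Let $H\subset\Sp(V)$ be a connected reductive group with maximal torus $T$. We suppose given a decomposition into $H$-submodules, compatible with the form in the obvious way,
\begin{equation}\label{graded}
V=V_1\oplus\dots\oplus V_m\oplus V_0\oplus V_m^\vee\oplus\dots\oplus V_1^\vee .
\end{equation}
We assume that $V_1,\dots,V_m$ are irreducible, and that $V_0$ is an orthogonal sum of pairwise non-isomorphic irreducible symplectic modules.

Let $\lambda$ be the cocharacter of $\Sp(V)$ of weight $m+1-i$ on $V_i$, for $i\geq1$, and of weight $0$ on $V_0$. Let $Q=LR$ be the stabilizer of the isotropic flag $W_i=V_1\oplus\dots\oplus V_i$. Here $L\supset H$ is the centralizer of $\lambda$, and $R$ is the unipotent radical. Let $Z$ be the centralizer of $T$ in $\Sp(V)$, and put
\[
n=\dim Z/(Z\cap Q),\qquad s=\dim (Z\cap L)/{\rm center}(L).
\]

A {\it Hodge cocharacter} is an element $\mu\in X_*(T)_\Q$ whose weights on $V$ are $\frac32,\frac12,-\frac12,-\frac32$, with multiplicities $1,h,h,1$. Given $\mu$, we choose a symplectic basis of eigenvectors for $T$ and $\lambda$. We name the corresponding weights $\pm\eps_0,\dots,\pm\eps_h$ of $\Sp(V)$ so that $\mu(\eps_0)=\frac32$ and $\mu(\eps_i)=\frac12$ for $i\ge1$, and we put $\lambda_i=\lambda(\eps_i)$. The roots on which $\mu$ is positive are
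\begin{equation}\label{roots}
2\eps_0,\qquad \eps_0+\eps_i,\qquad \eps_0-\eps_i,\qquad \eps_i+\eps_j\qquad(1\le i\le j\le h),
\end{equation}
and $\mu$ takes on them the values $3,2,1,1$. Let $d$, $e$, $d'$ be the number of these roots on which $\lambda$ is positive, zero, negative. Then $d+e+d'=\dim\FF$. Put
\[
c(\mu)=d-n+\max(0,e-s).
\]
If $V_0=0$, let $c'(\mu)$ be the number $d-n$ formed with the stabilizer $Q'$ of the Lagrangian $W_m$ in place of $Q$. Otherwise put $c'(\mu)=0$.

Let $F_0\in\FF$ be the flag defined by some $H$-conjugate of $\mu$. Let $\WW(F_0)$ be the set of $F\in\FF$ with the following property. There is a $T$-stable isotropic flag $W'_\bullet$ and a $T$-equivariant graded isometry from ${\rm gr}^{W'}V$ to \eqref{graded} which takes the filtration induced by $F$ to $F_0$. Here the graded space is formed with the $W_i'$ and their orthogonals.

\begin{lem}\label{codim}
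The closure of $\WW(F_0)$ has codimension at least $\max(c(\mu),c'(\mu))$ in $\FF$.
\end{lem}

\begin{proof}
The weight $0$ of $T$ does not occur in $V$. Hence $Z$ is the product of the general linear groups of the weight spaces, taken once for each pair of opposite weights. It acts transitively on the $T$-stable isotropic flags with given graded $T$-modules.

Any two parabolic subgroups contain a common maximal torus, and the Levi subgroups of $Q$ are conjugate under $R$. So the flags which induce $F_0$ on ${\rm gr}^WV$ form the orbit $RF_0$, of dimension $d'$. Hence $\WW(F_0)=ZRF_0$. The set $(Z\cap L)RF_0$ is stable under $Z\cap Q$, and has dimension at most $d'+\min(e,s)$. Therefore
\[
\dim\WW(F_0)\le n+d'+\min(e,s)=\dim\FF-c(\mu).
\]
The bound by $c'(\mu)$ follows in the same way from $\WW(F_0)\subset ZQ'F_0$.
\end{proof}

A non-empty finite collection $(\mu_v)$ of Hodge cocharacters is called {\it balanced} if
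\[
\sum\nolimits_v\mu_v(\det V_i)=0,\qquad i=1,\dots,m.
\]

\begin{prop}\label{count}
If $(\mu_v)$ is balanced, then $\max(c(\mu_v),c'(\mu_v))\ge h$ for some $v$.
\end{prop}

\begin{proof}
For each $v$, the restriction of $\eps_0$ to $T$ has multiplicity one in $V$. We distinguish two cases.

{\it Case I: $T$ has more than four distinct weights on $V$.} Then $Z=\GL_1^3$ if $h=2$, and $Z=\GL_1^4$ or $\GL_1^2\times\GL_2$ if $h=3$. In particular $n\le h-2$.

The character $\det{\rm Lie}\,R$ of $L$ is a product of powers of the $\det V_i$. So we can choose $v$ with
\begin{equation}\label{sign}
\mu_v(\det{\rm Lie}\,R)\ge0 .
\end{equation}
If $\lambda_0>0$, then $\lambda$ is positive on $2\eps_0$ and on at least one of $\eps_0\pm\eps_i$ for each $i$. Then $d\ge h+1$, and $c\ge h$.

If $\lambda_0\le0$, then each of the roots counted by $d$ contributes at most $2$ to \eqref{sign}. The negative of each root counted by $d'$ contributes at most $-1$. Hence $d'\le2d$. If $d\ge h+n$, we are done. If $d\le h-1$, then
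\[
c\ge\dim\FF-d'-(n+s)\ge\dim\FF-2(h-1)-\dim Z\ge3 .
\]
There remains $h=3$, $n=1$, $d=3$. Then $e\ge13-3-6=4$. Moreover $Z\cap L$ is a torus of dimension $4$ and $L\ne\Sp(V)$, so $s\le3$. Hence $c\ge3-1+1=3$.

{\it Case II: $T$ has the weights $\pm\beta$ with multiplicity $1$, and $\pm\alpha$ with multiplicity $h$.} For each $v$, the weight $\eps_0$ restricts to $\pm\beta$, and $\eps_1,\dots,\eps_h$ restrict either all to $\alpha$ or all to $-\alpha$. We have $Z=\GL_1\times\GL_h$.

The Weyl group of $H$ preserves $\{\pm\alpha\}$ and $\{\pm\beta\}$. If $\alpha$ and $\beta$ are proportional, then $\beta=\pm3\alpha$. Since strings of weights are unbroken, every root of $H$ is $\pm2\alpha$ or $\pm2\beta$, and the second possibility occurs only if $\alpha$ and $\beta$ are independent. Hence either $H=\SL_2$ and $V=\Sym^3\oplus\std^{h-1}$, or each irreducible constituent of $V$ has as its weights $\{\pm\alpha\}$, $\{\pm\beta\}$, or a single weight.

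If the constituent containing $\beta$ is a line, it is one of the $V_i$ or $V_i^\vee$. Since $(\mu_v)$ is balanced, we then have $\lambda_0>0$ for some $v$. Otherwise this constituent is self-dual and occurs once. It then lies in $V_0$, and $\lambda_0=0$ for all $v$.

{\it (II.1) $2\alpha$ is a root of $H$.} If $V=V_0$, then $h=2$ and $V=\Sym^3\oplus\std$, and $c=8-5=3$. Otherwise exactly one of $V_1,\dots,V_m$ has the weights $\pm\alpha$. Choose $v$ with $\lambda_0\ge0$. After renumbering, $(\lambda_1,\dots,\lambda_h)$ is $(t,-t)$, resp.\ $(t,0,-t)$, with $t>0$.

For $h=2$ we have $n=1$, and $\lambda$ is positive on $2\eps_1$, $\eps_0+\eps_1$, $\eps_0-\eps_2$. So $c\ge2$.

For $h=3$ we have $n=3$, and $\lambda$ is positive on $2\eps_1$, $\eps_1+\eps_2$, $\eps_0+\eps_1$, $\eps_0-\eps_3$. If $\lambda_0>0$, it is also positive on $2\eps_0$ and $\eps_0\pm\eps_2$, and $c\ge4$. If $\lambda_0=0$, then $L=\GL_2\times\Sp_4$, $e=5$ and $s=3$, and $c=4-3+2=3$.

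{\it (II.2) The roots of $H$ are $\pm2\beta$.} Then $\lambda_0=0$, and $|\lambda_1|,\dots,|\lambda_h|$ are distinct and non-zero. So $n=h(h-1)/2$, and $\lambda$ is positive on $h$ of the roots $\eps_0\pm\eps_i$. It vanishes on none of the $h(h+1)/2$ roots $\eps_i+\eps_j$. Since $(\mu_v)$ is balanced, $\mu_v(\alpha)$ takes both signs, and a change of sign replaces each $\lambda_i$ by $-\lambda_i$. For a suitable $v$, therefore, $\lambda$ is positive on at least half of the $\eps_i+\eps_j$. This gives $c\ge2+2-1$, resp.\ $c\ge3+3-3$.

{\it (II.3) $H=T$.} Then $V_0=0$. Choose $v$ with $\lambda_0>0$, and let $j$ be the number of $i\ge1$ with $\lambda_i>0$. The Lie algebra of the unipotent radical of $Q'$ is $\Sym^2W_m$, and $Z/(Z\cap Q')$ is the Grassmannian of $j$-planes in $h$-space. Hence
\begin{equation}\label{torus}
c'=h+1+\tfrac12j(j+1)-j(h-j).
\end{equation}
The values are $3,3,6$ for $h=2$, and $4,3,5,10$ for $h=3$.
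\end{proof}

\section{Symplectic monodromy}\label{symplectic}

\begin{theo}\label{sp}
Let $h=2$ or $3$, and $G=\Sp_{2h+2}$. Then no integral set is Zariski dense in $Y$.
\end{theo}

Note that here $1\le r\le h$. We spread $f$ out to a smooth projective morphism over a smooth $\OS$-scheme $\YY$, with locally free Hodge and de Rham cohomology. For $y\in\YY(\OS)$, let $\rho_{y,\ell}$ be the representation of ${\rm Gal}(\Qb/K)$ on $H^3(X_{y,\Qb},\Q_\ell)$. We collect the results which enter the proof.

{\bf Fact} (Faltings, cf.\ \cite{LV}, Lemma 2.3){\bf :} {\it For fixed $\ell$, the semisimplifications $\rho^{\rm ss}_{y,\ell}$ fall into finitely many isomorphism classes.}

{\bf Fact} (Serre \cite{Se2}, cf.\ \cite{Hu}, \S2){\bf :} {\it Fix $y$, and let $H_\ell$ be the Zariski closure of the image of $\rho^{\rm ss}_{y,\ell}$. Its rank is independent of $\ell$. After a finite extension of $K$, all $H_\ell$ are connected. In that case, for the places $v$ in a set of density one, the eigenvalues of the Frobenius at $v$ generate a free abelian group of this same rank.}

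Let $p$ be an odd prime, prime to $S$, and let $v$ be a place with $K_v=\Q_p$. Let $\Omega\subset\YY(\Z_p)$ be the residue disk at $v$ of a point of $\YY(\OS)$. Let $(D,\varphi)$ be the third crystalline cohomology, with $\Q_p$-coefficients, of the common reduction of the fibers over $\Omega$.

{\bf Fact} (cf.\ \cite{LV}, \S3){\bf :} {\it There is a rigid analytic map $\Phi$, from a closed polydisk with set of $\Q_p$-points $\Omega$ to the variety of flags in $D$, such that
\[
D_{\rm cris}(\rho_{y,p})\simeq(D,\varphi,\Phi(y)),\qquad y\in\Omega\cap\YY(\OS),
\]
compatibly with the cup product. At such a point $y$, the Taylor series of $\Phi$ and of the complex period map are both given by the formal solution over $K$ of the Gauss--Manin connection. The eigenvalues of $\varphi$ are those of the $\ell$-adic Frobenius at $v$} \cite{KM}.

{\bf Fact} (Bakker, Tsimerman \cite{BT}, Thm.~1.1){\bf :} {\it Let $G=\Sp_{2h+2}$, let $\Phi_\C$ be a local lift of the complex period map, and let $\WW$ be a closed subvariety of the flag variety. If an irreducible component of $\Phi_\C^{-1}(\WW)$ is Zariski dense in $Y_\C$, then its codimension is at least that of $\WW$.}

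The next lemma is \cite{LV}, Lemma 9.3, with $\dim Y$ replaced by $r$. We adapt the proof.

\begin{lem}\label{transc}
Let $\WW$ be a closed subvariety of codimension at least $r$ in the variety of flags in $D\otimes\Qb_p$. Then the set of $y\in\Omega\cap\YY(\OS)$ with $\Phi(y)\in\WW$ is not Zariski dense in $Y$.
\end{lem}

\begin{proof}
Suppose that it is dense. The analytic set $\Phi^{-1}(\WW)$ is defined over a finite extension of $\Q_p$, and has finitely many irreducible components. One of them contains a Zariski dense set of our points. Let $y$ be one of these. The affinoid algebra of the reduced component is a noetherian domain, and so injects into its completion at $y$. Hence no non-zero algebraic function vanishes on the formal completion of $\Phi^{-1}(\WW)$ at $y$.

Choose an isomorphism $\Qb_p\simeq\C$. This may change the embedding of $K$. It changes neither $r$ nor the condition on $G$, since the latter can be read off from the geometric $\ell$-adic monodromy. The complex germ $\Phi_\C^{-1}(\WW)$ at $y$ has the same formal completion as $\Phi^{-1}(\WW)$. So it has an irreducible component $B$ which is Zariski dense in $Y_\C$, and $\dim B\le\dim Y-r$.

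Now $B$ meets the Zariski open set on which $d\Phi_\C$ has rank $r$. Near a general point, $B$ is a union of smooth fibers of $\Phi_\C$, each of dimension $\dim Y-r$. It is therefore a single such fiber. The Kodaira--Spencer map vanishes along it, so $B$ lies in a fiber of $Y\to\M$. Since $r\ge1$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sp}]
Let $\Sigma\subset\YY(\OS)$ be Zariski dense. Since $Y$ is irreducible, one member of any finite partition of $\Sigma$ is again dense. So we may assume that $\rho^{\rm ss}_{y,\ell}$ is independent of $y\in\Sigma$ for one $\ell$. By compatibility and Chebotarev's theorem, the same then holds for every $\ell$.

We enlarge $K$ so that all $H_\ell$ are connected. We then choose an odd prime $p$, prime to $S$, which splits completely in $K$ and such that all places $v\mid p$ lie in Serre's set. This is possible because the split primes have positive density.

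For $y\in\Sigma$, choose a maximal flag $0=W_{y,0}\subset\dots\subset W_{y,m}$ of isotropic subrepresentations of $\rho_{y,p}\otimes\Qb_p$. Its successive quotients are irreducible. The space $W_{y,m}^\perp/W_{y,m}$ has no non-zero isotropic subrepresentation. It is therefore an orthogonal sum of pairwise non-isomorphic irreducible representations, and on each of them the form is unique up to a scalar. So there are only finitely many possibilities for the graded representation with its form. We may assume that it is independent of $y$, and we call it $V$.

Let $\widetilde H\subset{\rm GSp}(V)$ be the Zariski closure of the Galois image. It is isomorphic to $H_p\otimes\Qb_p$. For $v\mid p$, the functor $D_{\rm cris}$ is a fiber functor on the representations of $\widetilde H$, and over $\Qb_p$ it is isomorphic to the forgetful functor. Under such an isomorphism, $\varphi$ becomes an element $\varphi_v\in\widetilde H$. The Hodge filtration becomes a flag $F_v$ in $V$, which is defined by a cocharacter of $\widetilde H$, cf.\ \cite{Sa}, IV.2.

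By the choice of $p$, the semisimple part $\varphi_v^{\rm ss}$ generates a Zariski dense subgroup of a maximal torus of $\widetilde H$. After conjugation, we may assume that this torus $\widetilde T$ is the same for all $v\mid p$. The eigenvalues of $\varphi_v$ have complex absolute value $p^{3/2}$, so every multiplicative relation between them has degree zero. Hence $\widetilde T$ contains the scalars. Let $H$ and $T$ be the identity components of $\widetilde H\cap\Sp(V)$ and $\widetilde T\cap\Sp(V)$. We are now in the situation of section \ref{flags}. After a shift of the weights by $\frac32$, the flag $F_v$ is defined by an $H$-conjugate of a Hodge cocharacter $\mu_v$.

The collection $(\mu_v)_{v\mid p}$ is balanced. Indeed, the Galois character $\det V_i$ is Hodge--Tate, and pure of weight $w=3\dim V_i$. It therefore comes from an algebraic Hecke character \cite{Se1}, Ch.~III, whose infinity type $(n_\sigma)$ satisfies $n_\sigma+n_{\bar\sigma}=w$. Since $p$ splits completely, the $n_\sigma$ are its Hodge weights at the places $v\mid p$. Their average is $\frac32\dim V_i$, as required.

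By Proposition \ref{count} and Lemma \ref{codim}, there is a place $v$ for which the closure $\WW$ of $\WW(F_v)$ has codimension at least $h\ge r$. We may assume that $\Sigma$ lies in one residue disk $\Omega$ at $v$. For $y\in\Sigma$, the subspaces $D_{\rm cris}(W_{y,i})$ form a $\varphi$-stable isotropic flag in $D\otimes\Qb_p$. By the exactness of $D_{\rm cris}$, the associated graded space, with its form, its Frobenius, and the filtration induced by $\Phi(y)$, is isomorphic to $(V,\varphi_v,F_v)$.

In particular, there is an isometry $D\otimes\Qb_p\simeq V$ which takes $\varphi^{\rm ss}$ to $\varphi_v^{\rm ss}$, and we fix one. Subspaces stable under $\varphi^{\rm ss}$ are then $T$-stable, and maps commuting with $\varphi^{\rm ss}$ are $T$-equivariant. Hence $\Phi(y)\in\WW(F_v)$ for all $y\in\Sigma$. This contradicts Lemma \ref{transc}.
\end{proof}

\section{Finiteness}\label{descent}

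\begin{proof}[Proof of Theorem \ref{main}]
If $r=0$, we are in case (i). The case $r=1$ is excluded by Lemma \ref{curves}. If $r\ge2$, then Theorem \ref{sp} and Lemma \ref{abelian} exclude the cases (a) and (b) of Proposition \ref{list}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shaf}]
Smooth threefolds of degree $\delta$ in $\PP^N$ have finitely many Hilbert polynomials. So the elements of $\mathcal C_h$ give an integral set $\Sigma$ in the part $Y$ of the Hilbert scheme which parametrizes smooth Calabi--Yau threefolds of this degree with $h^{2,1}=h$. Note that $Y$ is open and closed in the locus of smooth subschemes. We apply Theorem \ref{main} to the irreducible components of the Zariski closure of $\Sigma$. This proves both assertions, with isomorphism over $\Qb$ in place of isomorphism over $K$.

Consider the scheme over $Y\times Y$ of polarized isomorphisms between two fibers. It is unramified, since $H^0(X,T_X)=0$. It is proper by \cite{MM}, since the fibers are not ruled. It is therefore finite and unramified, and remains so over $\OS$ once $S$ is enlarged. Hence any $\Qb$-isomorphism between two elements of $\mathcal C_h$ is defined over an extension of $K$ of bounded degree which is unramified outside $S$. By Hermite's theorem, all these extensions lie in one finite Galois extension $K'$.

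The elements of $\mathcal C_h$ which are $\Qb$-isomorphic to a given $X$ thus inject into $H^1({\rm Gal}(K'/K),{\rm Aut}(X_{K'},\mathcal O(1)))$. This set is finite.
\end{proof}

\section{Concluding remarks}

\begin{rem}
By the proof of Proposition \ref{list}, the surfaces in case (ii) of Theorem \ref{main} are of two kinds. Either $\VV$ has a rational summand with Hodge numbers $(1,2,2,1)$. Or it has multiplication by an imaginary-quadratic field, with an eigenspace of Hodge numbers $(1,2,1,0)$ and monodromy $\SL_4$. The finiteness of $\mathcal C_3$ is reduced to these two cases.
\end{rem}

\begin{rem}
The restriction to $h\le3$ is essential for our count. For $h=4$ and $j=1$, formula \eqref{torus} gives only $3$. The corresponding Galois representations are successive extensions of characters. They are expected to split, but we cannot prove this. We also note that Corollary \ref{shaf} is not effective.
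\end{rem}

\begin{rem}
The Bombieri--Lang conjecture would imply the finiteness of $\mathcal C_h$ for all $h$, since at high level all subvarieties of the moduli space are of general type \cite{Br}. The preprint \cite{BL} refers to an announcement of December 2026 by L.~Alp\"oge in connection with that conjecture. We have not seen the work announced, and nothing above depends on it.
\end{rem}

\end{document}
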